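\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A generic dichotomy for Hamilton-Jacobi equations with sign-changing discount}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation
\[
h(x,d_xu)+\lambda(x)u=c+V(x)
\]
and its evolutionary counterpart on a closed manifold of any dimension, where $h$ is a Tonelli Hamiltonian and $\lambda$ changes sign. For a $C^2$ open and dense set of potentials $V$, only two things can happen when the equation is solvable. Either it has exactly $2^k$ solutions for some $k\geq1$ and every bounded evolution converges to one of them, or there are uncountably many non-stationary time-periodic solutions. The main step is a closing lemma for minimizing orbits which assumes neither hyperbolicity nor extra regularity of solutions.
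\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n$. We are interested in the viscosity solutions of
\begin{equation}\label{HJs}\tag{HJs}
h(x,d_xu)+\lambda(x)u=c+V(x),
\end{equation}
and in the large time behavior of the solution $T_t\varphi$ of
\begin{equation}\label{HJe}\tag{HJe}
\partial_tu+h(x,\partial_xu)+\lambda(x)u=c+V(x),\qquad u(\cdot,0)=\varphi\in C(M).
\end{equation}
If $\lambda>0$, the comparison principle gives a single stationary solution which attracts all data. If $\lambda\equiv0$, Fathi's theorem \cite{F} says that every bounded solution of \eqref{HJe} converges.

The case where $\lambda$ changes sign was introduced by Jin, Yan and Zhao \cite{JYZ1}. They showed that \eqref{HJs} is solvable exactly when $c$ is at least
\[
c(V):=\inf_{\psi\in C^\infty(M)}\max_M\,\{h(x,d_x\psi)+\lambda\psi-V\},
\]
and that it has at least two solutions when $c>c(V)$. In that range, Ni and Wang \cite{NW} proved that the maximal solution $u_-$ and the minimal forward weak KAM solution $u_+$ satisfy
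\begin{equation}\label{threshold}
T_t\varphi\to u_-\ \text{ if }\min(\varphi-u_+)>0,\qquad T_t\varphi\to-\infty\ \text{ if }\min(\varphi-u_+)<0.
\end{equation}
Stability criteria and rates of convergence were obtained in \cite{RWY,NY,JYZ2}. These results leave aside the data which touch $u_+$, and every solution of \eqref{HJs} other than $u_-$ is such a datum. Time-periodic solutions of contact equations are known on the circle and for special equations on tori \cite{WYZ1,XYZ,WYZ2}. We prove that, generically and in every dimension, they exist as soon as Fathi's theorem fails. When it holds, we count the stationary solutions and find all the limits.

We assume throughout that $h$, $\lambda$ and $V$ are smooth and that
\begin{enumerate}
\item[(H1)] (Convexity) $h_{pp}$ is positive definite;
\item[(H2)] (Superlinearity) $h(x,p)/|p|\to\infty$ as $|p|\to\infty$;
\item[(H3)] (Fluctuation) $\min\lambda<0<\max\lambda$.
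\end{enumerate}
With $H=h+\lambda u-c-V$, the characteristic flow $\Phi_t$ is given by
\[
\dot x=H_p,\qquad \dot p=-H_x-\lambda p,\qquad \dot u=p\cdot H_p-H.
\]
For $c>c(V)$, let $\A=\A(V)$ be the union of the complete orbits in $\{H=0\}$ along which $u=u_+(x)$. An equilibrium in $\A$ is a \emph{saddle} if it is hyperbolic and its stable manifold has dimension $n$.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)} and fix $c\in\R$. In $C^\infty(M)$ with the $C^2$ topology there are three disjoint open sets $\mathcal O_0,\mathcal O_1,\mathcal O_2$, with dense union, such that:
\begin{enumerate}
\item[(0)] for $V\in\mathcal O_0$, \eqref{HJs} has no solution;
\item[(1)] for $V\in\mathcal O_1$, the set $\A$ consists of $k\geq1$ saddles and \eqref{HJs} has exactly $2^k$ solutions. For every $\varphi\in C(M)$, $T_t\varphi$ converges uniformly to one of them or to $-\infty$;
\item[(2)] for $V\in\mathcal O_2$, the set $\A$ is infinite and \eqref{HJe} has uncountably many non-stationary time-periodic solutions, no two of which are time translates.
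\end{enumerate}
If $h(x,-p)=h(x,p)$, the union is also dense in the $C^\infty$ topology.
\end{theorem}

The obstacle is that the recurrent part of $\A$ may contain neither equilibria nor periodic orbits. It is removed by the following closing lemma.

\begin{theorem}\label{closing}
Let $c>c(V)$ and let $K\subset\A(V)$ be a minimal set which is not an equilibrium. For every $\eta>0$ there is a smooth $V'$ with $\|V'-V\|_{C^2}<\eta$ such that $\A(V')$ contains a periodic orbit whose projection to $M$ lies within $\eta$ of that of $K$.
\end{theorem}

For $\lambda\equiv0$, closing minimizing orbits is the core of Ma\~n\'e's conjecture \cite{M2}. Figalli and Rifford \cite{FR} achieved it under a second order differentiability assumption on a critical subsolution, and Contreras \cite{C} for hyperbolic Ma\~n\'e sets and on surfaces. Our proof distinguishes cases by entropy. Positive entropy yields closed pseudo-orbits whose jumps are far from the rest of the pseudo-orbit. Zero entropy yields returns which separate slowly, and the discount then forces them to lie, to second order, on the graph of a smooth solution. This replaces the assumption in \cite{FR}.

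Section 2 contains the proofs. Section 3 shows that both alternatives occur for $|d_xu|^2+\lambda(x)u=c$ on every manifold.

\section{Proof of the main result}

We first treat saddles, then the orbits which generate periodic solutions, and then the closing lemma. We write $H[w]=H(x,d_xw,w)$. The letter $C$ denotes constants which may change from line to line.

\subsection{Solution semigroups and the set $\A$}

Fix $V$ with $c>c(V)$. Subtracting a smooth strict subsolution from the unknown and absorbing $c+V$ into $h$, we may assume that
\[
H=h+\lambda u,\qquad l\geq\delta>0,
\]
where $l$ is the Lagrangian of $h$. From now on $V$ denotes a further small potential. It replaces $H$ by $H-V$ and $l$ by $l+V$.

A \emph{lifted curve} is a Lipschitz curve $(\gamma,u)$ in $M\times\R$ with $\dot u=l(\gamma,\dot\gamma)-\lambda(\gamma)u$. It is \emph{calibrated} by $w$ if $u=w(\gamma)$. Put
\[
E(s,t)=E_\gamma(s,t)=\exp\int_s^t\lambda(\gamma(\tau))\,d\tau .
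\]
We use the following standard facts \cite{WWY,WY,NW}.
\begin{itemize}
\item $T_t\varphi(x)$ is the least $u(t)$ over lifted curves with $\gamma(t)=x$ and $u(0)=\varphi(\gamma(0))$. We write $T_t(x_0,u_0)$ when the initial point is prescribed. Dually, $T_t^+\varphi(x)$ is the greatest $u(0)$ with $\gamma(0)=x$ and $u(t)=\varphi(\gamma(t))$.
\item Minimizers are characteristics. Those with duration at least $1$ and bounded values have bounded speed. A bounded family $T_t\varphi$, $t\geq1$, is equi-Lipschitz, and its lower limit solves \eqref{HJs}.
\item Through each point, a solution of \eqref{HJs} has a backward calibrated ray, and a fixed point of $T^+$ has a forward one. Curves calibrated by a subsolution are characteristics in $\{H=0\}$.
\item If $w$ is Lipschitz, $g$ is continuous and $\partial_tw+H[w]\leq-g$ almost everywhere, then along every lifted curve
\begin{equation}\label{dom}
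E(s,t)\,(u-w)(t)\geq(u-w)(s)+\int_s^tE(s,\tau)\,g\,d\tau .
\end{equation}
\end{itemize}
By \cite{JYZ1,JYZ2}, $u_+=\lim_{t\to\infty}T_t^+0<0$. Set $\kappa=\delta/\|u_+\|_\infty$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(1)] A lifted curve on $[s,t]$ with $u\geq u_+(\gamma)$ and $u(t)<0$ satisfies
\begin{equation}\label{decay}
E(s,t)\,|u(t)|\leq Ce^{-\kappa(t-s)}.
\end{equation}
\item[(2)] Every subsolution $w$ satisfies $u_+\leq w\leq u_-$. A closed curve calibrated by $w$, on which $w<0$, lies in $\A$.
\item[(3)] $\A$ is nonempty, compact, and upper semicontinuous in $V$.
\item[(4)] If $(x,p,u)\in\A$, then in local coordinates
\begin{equation}\label{quad}
|u_+(y)-u-p\cdot(y-x)|\leq C|y-x|^2,\qquad |p'-p|\leq C|y-x|
\end{equation}
for every subgradient $p'$ of $u_+$ at $y$. In particular $\A$ is a Lipschitz graph over its projection to $M$, with which we identify it.
\end{enumerate}
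\end{lemma}

\begin{proof}
(1) The function $y=-E(s,\cdot)u$ satisfies $\dot y=-El$. So it is positive on $[s,t]$, and $\dot y\leq-\kappa y$.

(2) Apply \eqref{dom} and \eqref{decay} along a forward ray of $u_+$ and let $t\to\infty$. This gives $w\geq u_+$. The upper bound follows from $w\leq T_t(w+1)$ and \eqref{threshold}. On the closed curve, $E(0,t)\to0$ as in (1), so \eqref{dom} applied to $u_+$ gives $w\leq u_+$ there.

(3) The $\omega$-limit set of a forward ray of $u_+$ lies in $\A$. For small $V$, the functions $u_+^V$ are subsolutions of $H=1$, hence bounded in $W^{1,\infty}$ \cite{NW}. Any limit $v$ of them as $V\to0$ is a nonpositive fixed point of $T^+$, so $u_+\leq v\leq T_t^+0\to u_+$. Thus $u_+^V\to u_+$, and calibrated curves pass to the limit.

(4) Deforming the first unit arc of a forward ray shows that $u_+$ is semiconvex, with the initial momentum as a subgradient. At a point of $\A$, deforming the preceding unit arc gives the upper quadratic bound. The two bounds and semiconvexity give the estimate on $p'$.
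\end{proof}

At an equilibrium $x_0\in\A$ we have $\lambda u=l>0$, so $\lambda(x_0)<0$. One eigenvalue, transverse to $\{H=0\}$, equals $|\lambda(x_0)|$. On $\{H=0\}$ the linearization is conformally symplectic, so the other $2n$ eigenvalues come in pairs with sum $|\lambda(x_0)|$. Hence the stable dimension is at most $n$, and at a saddle the unstable eigenvalues in $\{H=0\}$ have real part larger than $|\lambda(x_0)|$. Consequently, an orbit in $\{H=0\}$ which converges backward to a saddle satisfies
\begin{equation}\label{fast}
d(\gamma(t),x_0)=o\big(E(t,0)\big)\qquad(t\to-\infty).
\end{equation}

\subsection{Saddles: counting and convergence}

\begin{proposition}\label{saddles}
Suppose that $\A$ consists of saddles $x_1,\dots,x_k$. Then conclusion {\rm(1)} of Theorem \ref{main} holds. This hypothesis, with $k$ unspecified, is $C^2$ open in $V$.
\end{proposition}

\begin{proof}
Openness follows from Lemma \ref{basic}(3), because a hyperbolic equilibrium remains the only complete orbit in a fixed neighborhood after a $C^1$ small change of the vector field.

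Let $u_i=u_+(x_i)$. Since a curve can wait at $x_i$, the function $T_t(x_i,u_i)$ decreases to a limit $b_i\geq u_+$. For $I\subset\{1,\dots,k\}$ put $v_I=\min\{u_-,\,b_i:i\in I\}$. For $\varphi\geq u_+$, let $I(\varphi)$ be the set of $i$ such that some forward ray of $u_+$ starts in $\{\varphi=u_+\}$ and converges to $x_i$.

\emph{Step 1: a solution $v$ equals $v_I$, where $I=\{i:v(x_i)=u_i\}$.} Clearly $v\leq v_I$. Let $(\gamma,u)$ be a backward ray of $v$ ending at $x$. If $u\geq0$ on it, then $v(x)\geq T_t0(x)\to u_-(x)$. Otherwise $u(t_0)<0$ for some $t_0$, and \eqref{dom}, \eqref{decay} give $u(t)-u_+(\gamma(t))\to0$ as $t\to-\infty$. So the $\alpha$-limit set lies in $\A$ and is a point $x_i$ with $i\in I$. Modify $\gamma$ on $[t,t+1]$ so that it starts at $x_i$, and lift it from the value $u_i$. The terminal value changes by $O(d(\gamma(t),x_i)/E(t,0))$, which tends to $0$ by \eqref{fast}. Thus $b_i(x)\leq v(x)$.

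\emph{Step 2: $T_t\varphi\to v_{I(\varphi)}$ whenever $\varphi\geq u_+$.} Along a forward ray starting in $\{\varphi=u_+\}$ we have $T_t\varphi=u_+$. Hence $T_t\varphi(x_i)\to u_i$ for $i\in I(\varphi)$. Together with \eqref{threshold}, this gives $\limsup T_t\varphi\leq v_{I(\varphi)}$. By Step 1, it remains to show that $\liminf T_t\varphi(x_i)=u_i$ implies $i\in I(\varphi)$.

Let $T_{t_j}\varphi(x_i)\to u_i$ with $t_j\to\infty$, and let $\gamma_j$ be minimizers. By \eqref{dom} and \eqref{decay}, their lifts approach the graph of $u_+$ uniformly on $[0,t_j]$. So any limit of translates $\gamma_j(s_j+\cdot)$ with $s_j\to\infty$ is calibrated by $u_+$. Continuing it by a forward ray if necessary, we see that it lies in $\A$ and is constant. Take small disjoint balls around $x_1,\dots,x_k$. Then there is $s_0$ such that, for large $j$, the arc $\gamma_j([s_0,t_j])$ lies in their union, hence in the ball around $x_i$. A limit of the $\gamma_j$ is therefore a forward ray from $\{\varphi=u_+\}$ to $x_i$.

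Finally, the only forward ray from $x_i$ is constant. Taking $\varphi$ which touches $u_+$ exactly on $\{x_i:i\in I\}$, we obtain from Step 2 a solution which touches $u_+$ at precisely these saddles. So there are exactly $2^k$ solutions. The remaining data are covered by \eqref{threshold}.
\end{proof}

\subsection{Blow-up along an orbit}

Let $(\gamma,p,u)$ be a nonconstant orbit in $\A$. Take Fermi coordinates $(s,q)\in\R\times\R^{n-1}$ in which $\gamma(s)=(s,0)$. Put $a(s,q)=u(s)+p_q(s)\cdot q$. The $1$-jet of $a$ along $\{q=0\}$ is the given orbit. Set $\xi=q/r$ and $\nabla=\partial_\xi$. The characteristic equations cancel the terms of order $r$ in Taylor's formula, so
\begin{equation}\label{blow}
r^{-2}H\big[a+r^2\phi(s,q/r)\big]\longrightarrow\mathcal H[\phi]:=\partial_s\phi+\lambda(\gamma(s))\phi+Q(s,\xi,\nabla\phi)
\end{equation}
as $r\to0$, in $C^\infty_{\rm loc}$ with respect to $(s,\xi)$. Here $Q(s,\xi,\pi)$ is a quadratic form in $(\xi,\pi)$. Its coefficients and their derivatives are bounded, and $B=Q_{\pi\pi}$ is positive definite, uniformly over $\A$. At an equilibrium we use the same construction with $q\in\R^n$.

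The rescaling is a contact transformation, under which $r^{-2}H$ converges smoothly to $\mathcal H$ as a function on $1$-jets. This remains true if the base orbit varies along a convergent sequence as $r\to0$. A \emph{strand} is an arc of an orbit of $\A$ at distance $O(r)$ from the base orbit. By \eqref{quad}, its rescaled jet
\[
(\xi,\pi,\upsilon)(s)=\big(q/r,\ (p_q-\partial_qa)/r,\ (u-a)/r^2\big)
\]
satisfies $|\pi|\leq C|\xi|$ and $|\upsilon|\leq C|\xi|^2$. The remaining momentum is determined by $H=0$. Hence strands converge smoothly, along subsequences, to characteristics of $\mathcal H$ which satisfy the same bounds.

\begin{lemma}\label{flat}
There is a smooth $\phi_0(s,\xi)$, quadratic in $\xi$, with $\mathcal H[\phi_0]=0$ and $|\phi_0|\leq C|\xi|^2$. If a limit of strands satisfies $|\xi(s)|=O(e^{\kappa s/4})$ as $s\to+\infty$, then it is \emph{flat}, meaning that $\upsilon=\phi_0(s,\xi)$ and $\pi=\nabla\phi_0(s,\xi)$ for all $s$.
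\end{lemma}

\begin{proof}
Let $\mathcal L$ be the Legendre transform of $Q$ in $\pi$, and put
\[
S_s(\zeta)=\int_s^\infty E(s,t)\,\mathcal L(t,\zeta,\zeta')\,dt .
\]
The functions $(u_+-a)/r^2$ vanish at $\xi=0$. By \eqref{quad} they satisfy $\mathcal H\leq o(1)$ almost everywhere, locally uniformly. Hence $S_s(\zeta)\geq0$ when $\zeta$ has compact support and $\zeta(s)=0$.

Let $-\phi_0(s,\xi)$ be the infimum of $S_s$ over compactly supported $\zeta$ with $\zeta(s)=\xi$. This is a quadratic form in $\xi$. Joining $\xi$ to $0$ on $[s,s+1]$, or $0$ to $\xi$ on $[s-1,s]$, gives the two bounds. By dynamic programming its matrix solves the Riccati equation $\mathcal H[\phi_0]=0$.

Along the limit strand, $\upsilon'=\mathcal L-\lambda\upsilon$. The growth bound and \eqref{decay} give $\upsilon(s)=-S_s(\xi)$. They also allow us to truncate $\xi$ at infinity and to integrate by parts. As $\xi$ is an extremal, every competitor $\zeta$ satisfies $S_s(\zeta)-S_s(\xi)=S_s(\zeta-\xi)\geq0$. So $\upsilon(s)=\phi_0(s,\xi(s))$. Differentiating in $s$ gives equality in Fenchel's inequality, that is, $\pi=\nabla\phi_0$.
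\end{proof}

We shall glue smooth functions $w$ to $u_+$ by a cutoff $0\leq\theta\leq1$. Put $W=\theta w+(1-\theta)u_+$ and $\bar p=\theta\,dw+(1-\theta)\,du_+$. As long as $dw$ and $(w-u_+)d\theta$ are bounded, convexity gives
\begin{equation}\label{glue}
H[W]\leq\theta H[w]+|w-u_+|\,|h_p(x,\bar p)\cdot d\theta|+C|w-u_+|^2|d\theta|^2\quad\text{a.e.}
\end{equation}

\subsection{Locked orbits and time-periodic solutions}

\begin{definition}
Let $\Gamma\subset\A$ be a hyperbolic equilibrium, or a periodic orbit whose Poincar\'e map in $\{H=0\}$ does not have the multiplier $1$. It is \emph{locked} if it is calibrated by a smooth $w$ with $H[w]\leq-\sigma\,d(\cdot,\Gamma)^2$ on $M$, for some $\sigma>0$.
\end{definition}

\begin{lemma}\label{lock}
Every periodic orbit or hyperbolic equilibrium in $\A$ can be locked by a $C^\infty$ small potential. The continuation of a locked orbit under a $C^2$ small potential is locked.
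\end{lemma}

\begin{proof}
Let $V_1$ be smooth, equal to $d(\cdot,\Gamma)^2$ near $\Gamma$ and positive elsewhere. Let $t>0$ be small. The definition of $\phi_0$ is intrinsic, so $w_0=a+\phi_0(s,q)$ is well defined near $\Gamma$. It satisfies $H[w_0]=O(|q|^3)$ and $|w_0-u_+|\leq C|q|^2$.

Use \eqref{glue} with a cutoff which depends only on $\log|q|$, equals $1$ near $\Gamma$, is supported in a thin tube, and has $|q||d\theta|$ small. The $q$-component of $h_p(x,\bar p)$ is $O(|q|)$, so $H[W]\leq tV_1/2$. Thus $W$ is a subsolution of $H-tV_1$ which is smooth near $\Gamma$ and strict off $\Gamma$. Mollifying it away from $\Gamma$ gives $w$.

An equilibrium stays hyperbolic for small $t$. For a periodic orbit, one multiplier is $e^{-\oint\lambda}\neq1$. The others are those of the Jacobi equation
\[
(\mathcal L_{\xi'})'+\lambda\mathcal L_{\xi'}=\mathcal L_\xi+2t\xi .
\]
Multiplying by $\xi$ and integrating over a period shows that it has no nonzero periodic solution for large $t$. By analyticity in $t$, the multiplier $1$ occurs only for a discrete set of $t$.

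Now let $\Gamma$ be locked. After a $C^2$ small perturbation it has a continuation $\Gamma'=\{q=q_0(s)\}$. Put
\begin{equation}\label{adjust}
w'=w+\chi\cdot\big(\alpha(s)+\beta(s)\cdot(q-q_0(s))\big),
\end{equation}
where $\chi$ is a fixed cutoff equal to $1$ near $\Gamma$, and $\alpha,\beta$ are chosen so that $\Gamma'$ lies in the $1$-jet of $w'$. The functions $\alpha,\beta,q_0$ are $C^1$ small, and constant for an equilibrium. By the characteristic equations, $(H-V)[w']$ vanishes on $\Gamma'$ together with its $q$-derivative. It is uniformly close to $H[w]$, and near $\Gamma$ so are its first two $q$-derivatives. Hence it is at most $-\frac\sigma2d(\cdot,\Gamma')^2$. Lemma \ref{basic}(2) puts $\Gamma'$ in $\A(V)$.
\end{proof}

The first case below extends the construction on the circle in \cite{WYZ1,XYZ}.

\begin{proposition}\label{periodic}
Suppose that $\A$ contains a locked periodic orbit, or a locked equilibrium which is not a saddle. Then conclusion {\rm(2)} of Theorem \ref{main} holds.
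\end{proposition}

\begin{proof}
\emph{A periodic orbit $\Gamma$ of least period $\tau$.} Near $\Gamma$ choose a smooth map $\vartheta$ to $\R/\tau\mathbb Z$ with $\vartheta(\Gamma(t))=t$. Let $Z\subset\R/\tau\mathbb Z$ be closed, nonempty and proper. Let $F\geq0$ be smooth with zero set $Z$; then $|F'|\leq C\sqrt F$. With a cutoff $\chi$ supported where $w<0$, put
\[
\psi(x,t)=-\chi(x)\,w(x)\,F(\vartheta(x)-t).
\]
On $\Gamma$ we have $\dot w+\lambda w=l\geq\delta$. Hence, near $\Gamma$ and with $D=d(\cdot,\Gamma)$,
\[
\eps\partial_t\psi+H[w+\eps\psi]\leq-\sigma D^2+\eps\big(-\delta F+CD\sqrt F\big)+C\eps^2F .
\]
For small $\eps$ this is nonpositive. Away from $\Gamma$ the subsolution $w$ is strict. So $w+\eps\psi$ is a $\tau$-periodic subsolution.

Let $\varphi=w+\eps\psi(\cdot,0)$. Then $T_{j\tau+t}\varphi$ is bounded and increases with $j$ to a $\tau$-periodic solution $U_Z\geq w+\eps\psi$. Following $\Gamma$, we see that $U_Z(\cdot,t)=w$ at $\Gamma(t+\zeta)$ exactly when $\zeta\in Z$. Thus $U_Z$ is not stationary, and it determines $Z$. There are uncountably many $Z$ up to rotation.

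\emph{An equilibrium $x_0$.} Its stable manifold has dimension less than $n$. So there are forward rays of $u_+$ which start arbitrarily near $x_0$ and leave a fixed small ball. Centering them at their exit times and taking a limit gives a nonconstant orbit $(\gamma,p,u)$ in $\A$ with $\gamma(-\infty)=x_0$. In particular $\A$ is infinite.

In a chart at $x_0$, define $\phi(x,t)$ by \eqref{adjust}, with $t$ in place of $s$ and $q_0=\gamma$, so that its $1$-jet at $\gamma(t)$ is this orbit. The function $\partial_t\phi+H[\phi]$ vanishes at $\gamma(t)$ with its differential, and tends to $H[w]$ in $C^2(M)$ as $t\to-\infty$. After a time shift, therefore,
\[
\partial_t\phi+H[\phi]\leq-\tfrac\sigma2\,d(x,\gamma(t))^2\qquad(t\leq0).
\]
By \eqref{dom} along forward rays, $w>u_+$ off $x_0$. Put $\eps=\frac12(w-u_+)(\gamma(0))$ and
\[
b_S(\cdot,t)=T_{t+S}\big(\gamma(-S),\ u(-S)+\eps E_\gamma(-S,0)\big).
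\]
Then $b_S\geq u_+$, $b_S\geq\phi$ for $t\leq0$, and $b_S(\gamma(0),0)\leq w(\gamma(0))-\eps$.

We claim that $b_S(\cdot,0)-u_+$ has a positive lower bound independent of $S$. It suffices to consider points $x$ with $b_S(x,0)\leq\frac12\max u_+$. For a minimizer $\tilde\gamma$ ending at such a point, \eqref{dom} and \eqref{decay} give
\[
\int_{-S}^0e^{\kappa|t|}d(\tilde\gamma,\gamma)^2\,dt\leq C(b_S-\phi)(x,0)\leq C .
\]
So $\int d(\tilde\gamma,\gamma)\,dt\leq C$. By \eqref{dom} again,
\[
(b_S-u_+)(x,0)\geq\eps E_\gamma(-S,0)/E_{\tilde\gamma}(-S,0)\geq\eps/C .
\]

Let $b$ be a locally uniform limit of $b_S$ along a sequence $S\to\infty$. It is a bounded solution on $M\times\R$. As $t\to-\infty$ we have $b\geq\phi\to w$. As $t\to+\infty$ we have $b\to u_-\geq w$, by the claim and \eqref{threshold}. For every large $\tau$, the $\tau$-periodic solution $\inf_{j\in\mathbb Z}b(x,t+j\tau)$ is therefore at most $w(\gamma(0))-\eps$ at $(\gamma(0),0)$, and at least $w(\gamma(0))-\eps/2$ at $(\gamma(0),\tau/2)$. A non-stationary solution has only countably many periods, so we obtain uncountably many.
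\end{proof}

\subsection{Returns in an aperiodic minimal set}

Let $K\subset\A$ be a minimal set which is neither an equilibrium nor a periodic orbit. A \emph{cycle} is a map $\mathcal C:\R/T\mathbb Z\to K$, $T\geq1$, made of finitely many orbit segments. The \emph{size} of a jump is the distance between the two one-sided limits. Distances between parameters are measured in $\R/T\mathbb Z$. The \emph{defect} and the \emph{gap} of $\mathcal C$ are
\[
\mathsf e=\sup_{t,\ 0\leq s\leq1}d\big(\mathcal C(t+s),\Phi_s\mathcal C(t)\big),\qquad
\mathsf g=\inf_{|t-t'|\geq1}d\big(\mathcal C(t),\mathcal C(t')\big).
\]

A jump at $t_0$ is \emph{$L$-isolated} if there is a scale $r\leq1/L$ such that the jump has size at most $r/L$, it is the only jump within time $2L$ of $t_0$, and
\[
d(\mathcal C(t),\mathcal C(t'))\geq Lr\qquad\text{whenever }|t-t_0|\leq L,\ |t'-t|\geq1 .
\]
Two observations follow from the Lipschitz continuity of the flow.
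\begin{enumerate}
\item[(O1)] Closing up an arc $\mathcal C|_{[t,t']}$ with $t'-t\geq1$ gives a cycle of defect at most $C(\mathsf e'+d(\mathcal C(t),\mathcal C(t')))$, where $\mathsf e'$ is the defect of the arc.
\item[(O2)] Let $R$ be large in terms of $L$, and let $r$ be small. Suppose that $\mathsf e\leq Cr$, that a jump at $0$ of size at most $r$ is the only one in $[-2L,2L]$, and that $d(\mathcal C(0),\mathcal C(t))\geq Rr$ for $|t|\geq1$. Then this jump is $L$-isolated, at scale $Lr$.
\end{enumerate}

\begin{proposition}\label{returns}
At least one of the following holds.
\begin{enumerate}
\item[(a)] For every $L$ there is a cycle whose jumps are all $L$-isolated.
\item[(b)] There is $z_\infty\in K$ with the following property. For every $R>1$ there are $J\geq1$, scales $r_k\to0$, orbits $\gamma_k$ in $K$ with $\gamma_k(0)\to z_\infty$, and times $0=t_0^k<\dots<t_J^k$ with $t^k_{i+1}-t^k_i\to\infty$, such that:
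\begin{itemize}
\item $d(\gamma_k(t^k_J),\gamma_k(0))\leq r_k$;
\item every $t\in[0,t^k_J]$ with $d(\gamma_k(t),\gamma_k(0))\leq Rr_k$ is within $1$ of some $t_i^k$;
\item $\limsup_k r_k^{-1}d(\gamma_k(t_i^k+t),\gamma_k(t))\leq C_Re^{\kappa t/4}$ for all $i$ and all $t\geq0$.
\end{itemize}
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (a) fails for some $L$. Fix an ergodic measure $\mu$ on $K$.

\emph{Step 1: there is $\beta>0$ such that every cycle satisfies}
\begin{equation}\label{dioph}
\mathsf e\geq T^{-\beta}/C .
\end{equation}
We use the cutting argument of \cite{HLMXZ,C}. Since $K$ has no closed orbit, $\mathsf e\to0$ forces $T\to\infty$. Suppose that there are cycles with $\mathsf e\to0$ and $\mathsf g/\mathsf e\to\infty$. Replace them by true orbits on consecutive intervals of lengths between $3L$ and $6L$. This moves points by at most $C_L\mathsf e$ and makes every jump $L$-isolated, which is excluded.

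So there are $\mathsf e_0$ and $R$ such that $\mathsf e\leq\mathsf e_0$ implies $\mathsf g\leq R\mathsf e$. By (O1), such a cycle can be replaced by one of at most half the length and of defect at most $C_1\mathsf e$. This can be repeated at most $\log_2T$ times. Hence $C_1^{\log_2T}\mathsf e>\mathsf e_0$, which is \eqref{dioph}.

\emph{Step 2: $\mu$ has zero entropy.} Suppose not. Write $d_t$ for the Bowen distance over $[0,t]$. By the Brin--Katok theorem \cite{BK}, there are $\mathsf h,\delta_0>0$ and a set $G$ with $\mu(G)\geq0.9$ such that, for large $t$, the $d_t$-balls of radius $2\delta_0$ centered in $G$ have measure at most $e^{-\mathsf ht}$.

Let $N$ be a large integer, and let $C_2$ exceed the Lipschitz exponent of the flow. Put
\[
m=N^2,\qquad r=e^{-C_2N},\qquad r_*=r^{(n+1)\beta+1}.
\]
Divide $K$ into $O(r_*^{-n})$ cells of diameter at most $r_*$. Partition the points $z$ according to the cells containing $z$ and $\Phi_{3m}z$. There are $e^{O(N)}$ atoms. Call an atom $P$ \emph{rich} if $\mu(\Phi_mP\cap G)\geq e^{-\mathsf hm/2}$. The rich atoms have total measure at least $1/2$.

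If $P$ is rich, $\Phi_mP$ cannot be covered by fewer than $e^{\mathsf hm/2}$ sets of $d_m$-diameter $2\delta_0$. Splitting $[m,2m]$ into $N$ intervals, we find $t\in[m,2m]$ such that $\Phi_tP$ contains $e^{\mathsf hN/2}$ points which are $\delta_0$-separated for $d_N$. Consider the unit orbit arcs starting at these points. By the choice of $C_2$, each arc comes within $r$ of at most $C/\delta_0$ others. So we can select $\Lambda\geq e^{\mathsf hN/3}$ of them at mutual distances larger than $r$. Each lies on the orbit segment $\Phi_{[0,3m]}y$ of some $y\in P$, which we call its \emph{detour}.

Choose $b=2^j\in[r^{-n},2r^{-n}]$. Divide an orbit segment $\gamma$ of duration $3mb$ into $b$ blocks of duration $3m$. By invariance of $\mu$, we can choose $\gamma$ so that at least $b/4$ even-numbered blocks start in rich atoms. Attach to each of these blocks its $\Lambda$ arcs. Group the blocks dyadically. Call an arc \emph{free at level $i$} if it is at distance at least $2Rr$ from the part of $\gamma$ formed by its group of $2^i$ blocks, with $R$ as in (O2).

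Suppose that two arcs from different blocks of one group of level $i$ are free at that level and come within $r$ of each other. Start at the close point on the earlier arc and follow its detour to the end of its block. Then follow $\gamma$ to the later block, and follow the later detour to the close point. This is a cycle with $T\leq r^{-n-1}$. It has one jump of size at most $r$ and two of size at most $r_*$, separated by times at least $m-1$.

By \eqref{dioph}, points of one detour at times differing by at least $1$ are at distance at least $m^{-\beta}/C\gg r$. Together with freeness and (O2), this makes the large jump $L$-isolated. Next, given $|t-t'|\geq1$, close up the arc between them which avoids the large jump. Then (O1) and \eqref{dioph} give $d(\mathcal C(t),\mathcal C(t'))\geq r^{(n+1)\beta}/C\gg r_*$. So the small jumps are $L$-isolated too. This is excluded.

Hence the free arcs in each group have disjoint $r/2$-neighborhoods, each of volume at least $r^{n-1}/C$. An arc which comes within $2Rr$ of an orbit segment lies within $CRr$ of that segment extended by unit time. Comparing volumes, we see that at most $C_Rbm$ arcs fail to be free at level $0$, and at most $C_Rbm$ more cease to be free at each later level. The number of free arcs at level $j$ is thus at least
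\[
b\Lambda/4-C_Rbm(j+1)\geq b\geq r^{-n}.
\]
Their neighborhoods have total volume at least $1/(Cr)$, which is absurd for large $N$.

\emph{Step 3: a partition whose atoms separate slowly.} Let $f=\Phi_1$, and fix $\chi\in(0,\kappa/4)$ which is not a Lyapunov exponent of $\mu$. Lyapunov charts \cite[Section 2]{LY} give a measurable $\rho:K\to(0,1]$ with $\rho\circ f\geq\rho/2$ and the following property for almost every $z$. If $d(f^ty,f^tz)\leq\rho(f^tz)$ for $t=0,\dots,m$, then for these $t$
\begin{equation}\label{pesin}
d(f^ty,f^tz)\leq Ce^{\chi t}\big(d(y,z)/\rho(z)+e^{-\chi m}\big).
\end{equation}
Indeed, split the chart at the rate $\chi$ and use the maximum norm. While the slow component dominates, the norm grows by at most $e^\chi$ per step. Once the fast component dominates, it keeps doing so and grows by at least $e^\chi$ per step, yet it is bounded at time $m$.

Following Ma\~n\'e \cite{M1}, let $G=\{\rho\geq\rho_0\}$ have measure close to $1$. Divide the points of $G$ with first return time $i$ into at most $C^i$ sets of diameter at most $\rho_0(2\operatorname{Lip}f)^{-i}$. Together with $K\setminus G$, these sets form a partition $\mathcal P$. Its Shannon entropy $\mathsf H(\mathcal P)$ is finite, because the return time is integrable. Let $\mathcal P^m=\bigvee_{t=0}^mf^{-t}\mathcal P$. Then \eqref{pesin} applies when $z\in G$ and $y\in\mathcal P^m(z)$. By Step 2, $\mathsf H(\mathcal P^m)=o(m)$.

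Let $\Sigma\subset\R^{n-1}$ be the intersection of $K$ with a small open transverse disc. In a short flow box over $\Sigma$, the measure $\mu$ is proportional to $\nu\otimes dt$, where the probability $\nu$ is invariant under the return map. Put $\alpha=2^{-n}$. Take $m$ to be a large fixed multiple of $k$, and restrict $\mathcal P^m$ and $G$ to a suitable slice of the box. By concavity of entropy and Markov's inequality, we obtain partitions $\mathcal Q_k$ of $\Sigma$ with $\mathsf H_\nu(\mathcal Q_k)=o(k)$, and sets $G_k$ with $\nu(G_k)\geq1-\alpha/2$, such that
\begin{equation}\label{slow}
d(\Phi_ty,\Phi_tz)\leq Ce^{\kappa t/4}\big(d(y,z)+2^{-k}\big)
\end{equation}
for $z\in G_k$, $y\in\mathcal Q_k(z)$ and $0\leq t\leq k$. We may take the $G_k$ in a fixed compact part of the disc.

\emph{Step 4: choosing the scale.} We average entropy over scales, in the spirit of \cite{HS}. Let $\mathcal D_j$ be the partitions of $\R^{n-1}$ into dyadic cubes of side $2^{-j}$. The \emph{core} of a cube is the concentric cube of half the side. Choose $z$ with law $\nu$, and $j$ uniformly among the integers in $[k/2,k]$. Averaging over translations of the grid, we may assume that $z$ lies in the core of $\mathcal D_j(z)$ with probability at least $2\alpha$. Then, with probability at least $\alpha$, this core carries a fraction at least $\alpha$ of the mass of the cube.

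Choose $i_k\to\infty$ with $i_k\mathsf H_\nu(\mathcal Q_k)=o(k)$. Call a point of $\mathcal D_j(z)$ \emph{bad} if its cube in $\mathcal D_{j+i_k}$ misses $\mathcal Q_k(z)$. Let $\omega_j(z)$ be the fraction of the mass of $\mathcal D_j(z)$ which is bad. The conditional mutual information $\mathsf I$ is an average of relative entropies, so
\begin{align*}
\int\omega_j\,d\nu\leq\int-\log(1-\omega_j)\,d\nu&\leq\mathsf I(\mathcal Q_k;\mathcal D_{j+i_k}\mid\mathcal D_j)\\
&=\mathsf H_\nu(\mathcal Q_k\mid\mathcal D_j)-\mathsf H_\nu(\mathcal Q_k\mid\mathcal D_{j+i_k}).
\end{align*}
The sum over $j$ is at most $i_k\mathsf H_\nu(\mathcal Q_k)=o(k)$. Hence there are $z_k\in G_k$ and $j_k\in[k/2,k]$ such that the cube $D_k=\mathcal D_{j_k}(z_k)$ has bad fraction $o(1)$ and core fraction at least $\alpha$. Pass to a subsequence with $z_k\to z_\infty$.

Given $R$, put $r_k=2^{-j_k}/(C_3R)$ with $C_3$ large. The core of $D_k$ contains a set $P_k$ of diameter at most $r_k$ and of relative mass at least some $c_R>0$. Consider the first return map to $D_k$. By Kac's lemma, at least half of $P_k$ returns to $P_k$ within $2/c_R$ steps. By invariance, the points which meet a bad point within that many steps have relative mass $o(1)$. So some point of $P_k$ returns to $P_k$ after $J\leq2/c_R$ steps without meeting a bad point. We may take $J$ independent of $k$.

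Let $\gamma_k$ be its orbit, and let $t_i^k$ be its visits to $D_k$. Their differences tend to infinity, as $z_\infty$ is not periodic. For large $C_3$, an orbit passing within $Rr_k$ of $P_k$ crosses $D_k$. Finally, by \eqref{slow}, a point $y\in D_k$ which is not bad satisfies
\[
d(\Phi_ty,\Phi_tz_k)\leq C2^{-j_k}\big(e^{\kappa t/4}+2^{-i_k}e^{C_2t}\big)\qquad(0\leq t\leq k).
\]
This proves (b).
\end{proof}

\subsection{Closing the returns}

The following local construction joins two flat strands. It plays the role of the connection and action estimates in \cite{FR}.

Fix a small $\eps>0$, put $N=1/\eps$, and let $N_1,\varrho\geq1$. Consider a blow-up along a convergent sequence of orbits of $K$, at scales $r_k\to0$. Define the tube
\[
\mathcal T_k=\{-N-1\leq s\leq N_1+N+1,\ |\xi|\leq10\varrho e^N\}.
\]
It is embedded for large $k$. Let $\xi_{\rm in},\xi_{\rm out},\xi_1,\dots,\xi_J$ be flat limits of strands, where $J\geq0$. Assume that on this range of $s$ there are a smooth curve $\xi_*$ and a smooth function $\phi$ with the following properties.
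\begin{enumerate}
\item[(i)] $\xi_*=\xi_{\rm in}$ for $s\leq0$, $\xi_*=\xi_{\rm out}$ for $s\geq N_1$, and $|\xi_*|\leq\varrho/2$. The graphs of $\xi_*,\xi_1,\dots,\xi_J$ are disjoint.
\item[(ii)] $\phi-\phi_0$ is supported in $[0,N_1]\times B_{\varrho/2}$, away from the graphs of $\xi_1,\dots,\xi_J$. Moreover $\xi_*'=Q_\pi(s,\xi_*,\nabla\phi(s,\xi_*))$.
\item[(iii)] $|\nabla^2(\phi-\phi_0)|+|\nabla^2\mathcal H[\phi]|\leq C\eps$.
\end{enumerate}

\begin{lemma}\label{surgery}
For large $k$ there are a smooth arc, which follows the incoming strand for $s\leq0$ and the outgoing strand for $s\geq N_1$, a smooth $V$, and a Lipschitz $W<0$ with the following properties. Let $\Gamma$ be the union of this arc and the other $J$ strands. The functions $V$ and $W-u_+$ are supported in $\{-N\leq s\leq N_1+N,\ |\xi|\leq\varrho e^N\}$, and
\[
\|V\|_{C^2}\leq C\eps,\qquad H[W]\leq V+C\eps\,d(\cdot,\Gamma)^2 .
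\]
Suitably parametrized, the arcs of $\Gamma$ are calibrated by $W$ for $l+V$. The constants do not depend on $\eps,N_1,\varrho,J$.
\end{lemma}

\begin{proof}
Interpolating in $(0,N_1)$, choose smooth functions $\xi_*^k\to\xi_*$ and $\upsilon_*^k\to\phi(\cdot,\xi_*)$ which agree with the incoming strand for $s\leq0$ and with the outgoing one for $s\geq N_1$. They define a curve $(x(s),u(s))$ in $M\times\R$. Let $p(s)$ minimize $h(x(s),\cdot)$ on the hyperplane $p\cdot x'=u'$. Then $h_p$ is a positive multiple of $x'$, and on the two strands $p$ is the true momentum. By the implicit function theorem in the rescaled variables, the rescaled momentum converges smoothly to $\nabla\phi(\cdot,\xi_*)$.

The rescaled jets of the other strands also converge to those of $\phi$. Since the graphs are disjoint, we can add to $\phi$ small corrections, affine in $\xi$ and cut off near each graph. We obtain $\phi_k\to\phi$ in $C^\infty$ such that $w=a+r_k^2\phi_k$ has exactly the prescribed $1$-jet on $\Gamma$.

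Choose a cutoff $\theta=\theta_1(s)\,\theta_2(\log(|\xi|/\varrho))$ with the stated support, equal to $1$ on $[0,N_1]\times B_\varrho$, and satisfying
\[
|\partial_s\theta|+|q|\,|\partial_q\theta|\leq C\eps .
\]
Set $V=\theta H[w]$ and $W=\theta w+(1-\theta)u_+$. Since $\mathcal H[\phi]$ is supported where $\theta=1$, \eqref{blow} and (iii) give $\|V\|_{C^2}\leq C\eps+o(1)$. On $\Gamma$, the function $W$ has the prescribed $1$-jet and $H[W]=V$. So the arcs are calibrated when parametrized by $\dot x=h_p$.

Let $D=d(\cdot,\Gamma)$. It is comparable to the distance from $\Gamma$ within a slice $s=\text{const}$. We claim that $|w-u_+|\leq CD^2$ where $d\theta\neq0$. If the nearest point in the slice is on an unmodified strand, this follows from \eqref{quad} and $|\partial_q^2w|\leq C$. Otherwise $s\in[0,N_1]$ and $|\xi|\geq\varrho$. Then $D\geq|q|/C$, and both $w$ and $u_+$ are within $C|q|^2$ of $a$.

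Where $\partial_q\theta\neq0$, both $D$ and the $q$-component of $h_p(x,\bar p)$ are $O(|q|)$. Thus $|h_p\cdot d\theta|+D|d\theta|\leq C\eps$, and \eqref{glue} finishes the proof.
\end{proof}

As in \cite{FR}, we use Mai's form of the linear algebra behind Pugh's closing lemma.

\begin{lemma}[\cite{Mai}; see also \cite{FR}]\label{mai}
Let $(P_i)_{i\geq0}$ be linear automorphisms of a Euclidean space, and let $0<\eps<1/2$. There are $\rho$ and $N_1$ with the following property. Let $x_0,\dots,x_J$ be any finite list of distinct points, two of which lie in $B_2$. Then there are $i_1<i_2$ and points $y_0=x_{i_2},y_1,\dots,y_{N_1}=x_{i_1}$ in $B_\rho$ such that $|P_i(y_{i+1}-y_i)|\leq\eps\varrho_i$ for $i<N_1$. Here $\varrho_i>0$ is the distance from $P_iy_i$ to $P_i(\{x_j:i_1<j<i_2\}\cup\partial B_\rho)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{closing}]
We may assume that $K$ is not a periodic orbit. Fix a small $\eps$. We first construct a smooth embedded closed curve $\Gamma$ near $K$, a smooth $V_0$ and a Lipschitz $W<0$ such that $W$ calibrates $\Gamma$ for $l+V_0$ and
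\begin{equation}\label{goal}
\|V_0\|_{C^2}\leq C\eps,\qquad H[W]\leq V_0+C\eps\,d(\cdot,\Gamma)^2\quad\text{on }M .
\end{equation}

\emph{Case (a) of Proposition \ref{returns}.} Take any sequence of $L_k$-isolated jumps with $L_k\to\infty$. Blow up along the outgoing strands at the isolation scales. Both strands converge to $\xi\equiv0$, which is flat. So Lemma \ref{surgery} applies with $\xi_*=0$, $\phi=\phi_0$, $J=0$ and $N_1=\varrho=1$. Arguing by contradiction, we find $L=L(\eps)$ such that its conclusion holds at every $L$-isolated jump.

For large $L$, isolation also makes the tubes of different jumps disjoint and keeps the rest of the cycle out of them. Performing all the connections gives \eqref{goal}. The resulting curve is embedded: two unmodified parts which met would coincide until they entered a tube.

\emph{Case (b), when (a) fails.} Let $\phi_0$ belong to the orbit of $z_\infty$. Flat strands solve the linear equation
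\[
\xi'=Q_\pi(s,\xi,\nabla\phi_0)=:A(s)\xi ,
\]
where $A$ and $A'$ are bounded. Let $P(s)$ be its fundamental matrix. Take $\rho$ and $N_1$ from Lemma \ref{mai} for $P_i=P(i)$. Choose $\varrho$ such that $P(s)B_\rho\subset B_{\varrho/2}$ throughout the tube. Then choose $R$ so large that every strand meeting the tube has $|\xi(0)|<R/4$, and apply (b).

Blow up along $\gamma_k$. Along a subsequence the $J+1$ strands converge, and their limits are flat by Lemma \ref{flat}. Keep those with $|\xi(0)|\leq R/2$, in the order of time. The first and last start in $B_2$.

These limits are distinct. Otherwise take two consecutive passages with the same limit. The segment of $\gamma_k$ between them is a cycle with one jump of size $o(r_k)$, and the rest of it stays at distance at least a fixed multiple of $r_k$ from the jump. By (O2), case (a) would hold.

Apply Lemma \ref{mai} to the points $\xi_i(0)$. We close the segment of $\gamma_k$ between the passages $i_1$ and $i_2$, so that $\xi_{\rm in}=\xi_{i_2}$ and $\xi_{\rm out}=\xi_{i_1}$. Let $\zeta$ increase smoothly from $0$ to $1$ inside $(0,1)$. Let $\chi$ be a bump function equal to $1$ near $0$, with small support. For $s\in[i,i+1]$, $0\leq i<N_1$, put
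\begin{gather*}
\xi_*(s)=P(s)\big(y_i+\zeta(s-i)(y_{i+1}-y_i)\big),\qquad \pi_*=B^{-1}(\xi_*'-A\xi_*),\\
\psi(s,\xi)=\pi_*(s)\cdot(\xi-\xi_*(s))\ \chi\big((\xi-\xi_*(s))/\varrho_i\big),
\end{gather*}
and put $\psi=0$ for the other values of $s$. Then $|\pi_*|+|\pi_*'|\leq C\eps\varrho_i$, and $\xi_*$ stays at distance at least $\varrho_i/C$ from the intermediate strands and from $P(s)\partial B_\rho$. So (i) and (ii) hold with $\phi=\phi_0+\psi$. Moreover,
\[
\mathcal H[\phi]=(\partial_s+A\xi\cdot\nabla)\psi+\lambda\psi+\tfrac12B\nabla\psi\cdot\nabla\psi
\]
and $(\partial_s+A\xi\cdot\nabla)(\xi-\xi_*)=A(\xi-\xi_*)-B\pi_*$. Differentiating twice gives (iii). Lemma \ref{surgery} now gives \eqref{goal}.

\emph{Conclusion.} There is a smooth $V_1\geq d(\cdot,\Gamma)^2$, vanishing on $\Gamma$, whose $C^2$ norm is bounded in terms of $M$ only. Indeed, take a multiple of the square of the regularized distance \cite[Chapter VI]{S}, and interpolate it with $d(\cdot,\Gamma)^2$ in a very thin tube. By \eqref{goal}, $W$ is a subsolution for the potential $V_0+C\eps V_1$, and it still calibrates $\Gamma$. By Lemma \ref{basic}(2), $\Gamma$ is a periodic orbit in the new set $\A$. The potential has $C^2$ norm $O(\eps)$.
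\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Return to the notation of the introduction. Let $\mathcal O_0=\{V:c<c(V)\}$. Within $\{V:c>c(V)\}$, define $\mathcal O_1$ and $\mathcal O_2$ by the hypotheses of Propositions \ref{saddles} and \ref{periodic}. These sets are open and have the stated properties, so they are disjoint. The set $\{c=c(V)\}$ is nowhere dense, since adding a constant to $V$ shifts $c(V)$. It remains to show that a nonempty open set $\mathcal U\subset\{c>c(V)\}$ which misses $\mathcal O_2$ meets $\mathcal O_1$.

Let $V\in\mathcal U$. By Theorem \ref{closing} and Lemma \ref{lock}, every minimal set in $\A(V)$ is an equilibrium, and the hyperbolic ones are saddles.

For a $C^\infty$ dense set of $V$, all equilibria over $\{\lambda<0\}$ are hyperbolic. To see this, let $p_0(x)$ minimize $h(x,\cdot)$, and put $g=(c+V-h(x,p_0))/\lambda$. The equilibria are given by the $n$ equations $dg=p_0$. If $\mu_1,\dots,\mu_{2n}$ are the eigenvalues in $\{H=0\}$, non-hyperbolicity implies $\prod_{i\leq j}(\mu_i+\mu_j)=0$. This product is a polynomial in the Hessian of $V$. It is not identically zero: if $h_{pp}D^2V$ has distinct positive eigenvalues $tb_i$ with $t$ large, the $\mu_i$ are asymptotic to $\pm\sqrt{tb_i}$, and each such pair has sum $|\lambda|$. Thom's transversality theorem gives the assertion.

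Among the $V\in\mathcal U$ for which all equilibria in $\A(V)$ are hyperbolic, choose one minimizing their number, which is finite. By upper semicontinuity and this choice, their continuations all belong to $\A(V')$ for $V'$ near $V$.

We claim that no nonconstant orbit $\gamma$ in $\A(V)$ converges backward to one of them, say $x_i$. Otherwise let $V'=V-\eps\chi$, where $\chi\geq0$ is positive at $\gamma(0)$ and vanishes near $x_i$. The equilibrium is unchanged and lies in $\A(V')$, so $u_+'(x_i)=u_+(x_i)$. Apply \eqref{dom} to $u_+'$ along $\gamma$, with $g=\eps\chi$, and let the final time tend to infinity. We get
\[
(u_+'-u_+)(\gamma(t))\geq\eps\int_t^\infty E(t,\tau)\chi(\gamma(\tau))\,d\tau\geq\eps E(t,0)/C\qquad(t\leq0).
\]
The left side is $O(d(\gamma(t),x_i))$, which contradicts \eqref{fast}.

Suppose now that $\A(V)$ contains a nonconstant orbit. Its $\alpha$-limit set contains a minimal set, hence a saddle $x_i$. By the claim, the orbit does not converge backward to $x_i$. It therefore comes arbitrarily close to $x_i$ and then leaves a fixed small neighborhood. A limit taken at the exit times is a nonconstant orbit of $\A(V)$ converging backward to $x_i$, against the claim. Hence $V\in\mathcal O_1$.

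If $h$ is even in $p$, then $\dot u=p\cdot h_p\geq0$ on $\{H=0\}$, with equality only at $p=0$. So every minimal set is an equilibrium and Theorem \ref{closing} is not needed. All the other perturbations are $C^\infty$ small, which proves the last statement. \qed

\section{An illustrating example and concluding remarks}

\begin{example}
On any $M$, let $c>0$ and consider
\begin{equation}\label{ex}
\partial_tu+|\partial_xu|^2+\lambda(x)u=c .
\end{equation}
\end{example}

The zero function is a strict subsolution. The equilibria with $u<0$ lie over the critical points $x_0$ of $\lambda$ in $\{\lambda<0\}$, and $u=c/\lambda(x_0)$ there. Put $\kappa_0=|\lambda(x_0)|$. The eigenvalues in $\{H=0\}$ solve
\[
\mu^2-\kappa_0\mu-2c\,\ell/\kappa_0=0,
\]
where $\ell$ ranges over the eigenvalues of the Hessian of $\lambda$. Thus a nondegenerate critical point gives a hyperbolic equilibrium, whose stable dimension is $n$ exactly when it is a local minimum.

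\begin{proposition}
\begin{enumerate}
\item[(1)] Suppose that $\lambda$ has only one critical point in $\{\lambda<0\}$, and that it is nondegenerate. Then for every $c>0$, \eqref{ex} has exactly two stationary solutions, and every bounded solution converges to one of them.
\item[(2)] Suppose that $\lambda$ has a nondegenerate critical point in $\{\lambda<0\}$ which is not a local minimum. Then for small $c>0$, \eqref{ex} has non-stationary time-periodic solutions of every sufficiently large period.
\end{enumerate}
Both conclusions persist under $C^2$ small potentials.
\end{proposition}

\begin{proof}
(1) On $\A$ we have $\dot u=2|p|^2$. So every orbit in $\A$ tends in both directions to the unique equilibrium, and is therefore constant. Apply Proposition \ref{saddles}.

(2) Let $\chi$ be a cutoff equal to $1$ near the critical point $x_0$, with small support. Put $D=d(\cdot,x_0)$ and $v=\chi\,(1/\lambda+D^2)$. Then $|dv|\leq CD$ and
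\[
H[cv]=c^2|dv|^2+c\,(\chi-1+\chi\lambda D^2)\leq(Cc^2-c/C)\,D^2 .
\]
For small $c$, the equilibrium lies in $\A$ by Lemma \ref{basic}(2) and is locked by $cv$. Apply the second case in the proof of Proposition \ref{periodic}.
\end{proof}

For $M=\mathbb S^1$ and $\lambda=\sin x$, part (1) recovers the exact count in \cite{JYZ1} and adds the convergence of all bounded solutions.

\begin{remark}
The proof of Theorem \ref{closing} uses (H3) only through the existence of $u_+$ and its properties in Lemma \ref{basic}, and it does not use $u_-$. These properties also hold when $\lambda$ is a negative constant. Then $-u_+$ is the value function of the discounted problem $\inf\int_0^\infty e^{\lambda t}\,l(\gamma,\dot\gamma)\,dt$. So, after a $C^2$ small change of potential, every such problem has an optimal steady state or an optimal cycle.
\end{remark}

\begin{remark}
For general $h$, density is proved only in the $C^2$ topology, which corresponds to $C^1$ perturbations of the characteristic vector field, as in Pugh's closing lemma. We also do not describe all the bounded solutions in alternative (2).
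\end{remark}

\begin{thebibliography}{99}
\bibitem{BK} M. Brin, A. Katok, On local entropy, in \emph{Geometric Dynamics}, Lecture Notes in Math. 1007, Springer, 1983.
\bibitem{C} G. Contreras, Proof of the $C^2$ Ma\~n\'e's conjecture on surfaces, arXiv:2408.01009.
\bibitem{F} A. Fathi, Sur la convergence du semi-groupe de Lax-Oleinik, C. R. Acad. Sci. Paris S\'er. I 327 (1998), 267--270.
\bibitem{FR} A. Figalli, L. Rifford, Closing Aubry sets I, Comm. Pure Appl. Math. 68 (2015).
\bibitem{HS} M. Hochman, P. Shmerkin, Local entropy averages and projections of fractal measures, Ann. of Math. 175 (2012).
\bibitem{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu, Y. Zhang, Ergodic optimization theory for a class of typical maps, arXiv:1904.01915.
\bibitem{JYZ1} L. Jin, J. Yan, K. Zhao, Nonlinear semigroup approach to Hamilton-Jacobi equations---A toy model, arXiv:2202.06525.
\bibitem{JYZ2} L. Jin, J. Yan, K. Zhao, On the inhomogeneous discounted Hamilton-Jacobi equations, arXiv:2605.05670.
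\bibitem{LY} F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms I, Ann. of Math. 122 (1985).
\bibitem{Mai} J. Mai, A simpler proof of $C^1$ closing lemma, Sci. Sinica Ser. A 29 (1986).
\bibitem{M1} R. Ma\~n\'e, A proof of Pesin's formula, Ergodic Theory Dynam. Systems 1 (1981).
\bibitem{M2} R. Ma\~n\'e, Generic properties and problems of minimizing measures of Lagrangian systems, Nonlinearity 9 (1996), 273--310.
\bibitem{NW} P. Ni, L. Wang, A nonlinear semigroup approach to Hamilton-Jacobi equations--revisited, arXiv:2202.11315.
\bibitem{NY} P. Ni, J. Yan, A PDE formulation of Lyapunov stability for contact-type Hamilton-Jacobi equations, arXiv:2604.24329.
\bibitem{RWY} Y. Ruan, K. Wang, J. Yan, Lyapunov stability and uniqueness problems for Hamilton-Jacobi equations without monotonicity, arXiv:2501.08556.
\bibitem{S} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, 1970.
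\bibitem{WWY} K. Wang, L. Wang, J. Yan, Variational principle for contact Hamiltonian systems and its applications, J. Math. Pures Appl. 123 (2019).
\bibitem{WY} K. Wang, J. Yan, Ergodic problems for contact Hamilton-Jacobi equations, arXiv:2107.11554.
\bibitem{WYZ1} K. Wang, J. Yan, K. Zhao, Time-periodic solutions of contact Hamilton-Jacobi equations on the circle, arXiv:2112.14896.
\bibitem{WYZ2} K. Wang, J. Yan, K. Zhao, Time periodic and almost periodic viscosity solutions of contact Hamilton-Jacobi equations on $\mathbb T^n$, arXiv:2310.13903.
\bibitem{XYZ} Y. Xu, J. Yan, K. Zhao, Stability of solutions to contact Hamilton-Jacobi equation on the circle, arXiv:2401.14679.
\end{thebibliography}
\end{document}
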